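\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Differential forms and Witt vector cohomology of alterations]{Differential forms and Witt vector cohomology of alterations in characteristic $p$}
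\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the cohomological pathologies of a variety in characteristic $p$ can be removed by an alteration. For every $p$ we construct a surface $X$ such that each smooth proper variety $Y$ dominating $X$ has infinite $\Br(Y)[p]$ and non-finitely generated $H^2(Y,W\cO_Y)$. In particular, no Hodge--Witt variety dominates $X$. We also show that each such $Y$ has abelian \'etale covers with non-closed global $1$-forms and with torsion in crystalline cohomology. Hence Hodge--de Rham degeneration with finite monodromy coefficients cannot be restored either. Every proper variety of dimension at least two has an alteration with the same properties as $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Since the work of de Jong \cite{dJ}, many problems about a variety $X$ in characteristic $p$ have been solved by replacing $X$ with a better variety $Y$ that dominates it. One would like to know how good $Y$ can be made. Bhatt asked whether $Y$ can be chosen smooth, projective and liftable to characteristic zero, and van Dobben de Bruyn \cite{vDdB} showed that in general it cannot. His obstruction concerns the lifting of morphisms and line bundles. It leaves open whether $Y$ can still have well behaved cohomology.\\

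Let $k$ be an algebraically closed field of characteristic $p>0$, and let $W=W(k)$. Varieties over $k$ are integral, and we say that $Y$ \emph{dominates} $X$ if there is a dominant rational map $Y\dashrightarrow X$. This map may be inseparable, and $\dim Y$ may exceed $\dim X$. The $p$-adic cohomology of a smooth proper variety $Y$ is governed by the Hodge--de Rham and the slope spectral sequences
\[
H^j(Y,\Omega^i_Y)\Longrightarrow H^{i+j}_{\dR}(Y),\qquad
H^j(Y,W\Omega^i_Y)\Longrightarrow H^{i+j}_{\cris}(Y/W).
\]
In characteristic zero the first one degenerates at $E_1$, for $Y$ and for all its finite \'etale covers. The second one degenerates at $E_1$ if and only if $Y$ is \emph{Hodge--Witt}, that is, all the $H^j(Y,W\Omega^i_Y)$ are finitely generated over $W$ (cf. \cite{IR} IV.4). This leads to two cohomological forms of Bhatt's question. Is every variety dominated by a smooth proper variety $Y$ such that
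\begin{enumerate}
\item[(I)] the Hodge--de Rham spectral sequence of every finite \'etale cover of $Y$ degenerates?
\item[(II)] $Y$ is Hodge--Witt?
\end{enumerate}
Both have a positive answer for curves. We show that both have a negative answer in every dimension $\geq 2$ and for every $p$.\\

The counterexample is a generically \'etale cover $X$ of the square of an ordinary elliptic curve, constructed in \ref{ss:surfaces}. Our first result answers (I) (cf. Corollary \ref{cor:tower}).

\begin{introth}\label{thA}
There is a smooth projective surface $X$ over $k$ with the following property. Let $Y$ be a smooth proper variety dominating $X$, and let $\ell$ be any prime, possibly equal to $p$. Then there are $c>0$ and an infinite tower of connected \'etale Galois covers $Y_m\to Y$, whose groups are abelian $\ell$-groups, such that for all large $m$
\begin{enumerate}
\item $\rank\big(d:H^0(Y_m,\Omega^1)\to H^0(Y_m,\Omega^2)\big)\geq c\cdot\deg(Y_m/Y)$;
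\item $\dim_k H^2_{\cris}(Y_m/W)[p]\geq c\cdot\deg(Y_m/Y)$.
\end{enumerate}
\end{introth}

The first surfaces with non-closed global $1$-forms are due to Mumford \cite{Mum}, and we build $X$ with his device for making forms regular. A non-closed form stays non-closed under separable maps, so the content of the theorem lies in the inseparable case. By Deligne--Illusie (\cite{DI} Corollaire 2.4), statement (1) prevents $Y$ from lifting to $W_2(k)$.

The second result answers (II). It concerns $Y$ itself, with no further cover (cf. Theorem \ref{th:witt}).

\begin{introth}\label{thB}
Let $X$ be the surface of Theorem \ref{thA}, and let $Y$ be any smooth proper variety dominating $X$. Then $H^2(Y,W\cO_Y)$ is not finitely generated over $W$, and $\Br(Y)[p]$ is infinite. In particular $Y$ is not Hodge--Witt.
\end{introth}

Surfaces whose $H^2(W\cO)$ is not finitely generated go back to Serre \cite{Ser}. Supersingular K3 surfaces have this property and also have infinite $\Br[p]$, see \cite{Art}. But neither property passes to dominating varieties in general. For example, when $p\equiv3\bmod 4$ the Fermat quartic is supersingular and is dominated by $\mathbb{P}^2$ (\cite{Shi}).

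The third result says that such varieties lie above every variety of dimension at least two (cf. Theorem \ref{th:all}).

\begin{introth}\label{thC}
Every proper variety $V$ of dimension $\geq2$ has a smooth projective generically \'etale alteration $V'$ such that the conclusions of Theorems \ref{thA} and \ref{thB} hold for all smooth proper varieties dominating $V'$.
\end{introth}

One variant of (I) is not settled here: we do not know whether there is an $X$ for which every dominating $Y$ has a non-closed $1$-form on $Y$ itself. We prove this only for surfaces $Y$ whose inseparable degree over $X$ is bounded in advance (Corollary \ref{cor:bounded}).\\

Let us outline the argument. On $X$, the forms coming from the abelian surface vanish along the preimage of an ample divisor. They therefore stay regular when multiplied by functions with small poles. The difficult case is a map $Y\dashrightarrow X$ whose differential has rank one, since all forms pulled back from $X$ are then closed. We apply the Cartier operator $C$ of $Y$ to these forms. A computation in the function field shows that, for some $n$, the iterate $C^{n-1}$ turns a suitable \emph{rational} form into a non-closed one. The integer $n$ depends on $Y$, so the poles of this form cannot be bounded when $X$ is chosen. However, an \'etale isogeny increases the degree of the ample divisor and does not change $n$. On a large enough \'etale cover we can thus start from a regular form, and Theorem \ref{thA} follows. For Theorem \ref{thB} we take a cover of $p$-power degree. A non-closed form makes two cohomology groups of the cover infinite in size, and this passes down to $Y$ because a $p$-group acts unipotently in characteristic $p$.\\

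Section 1 recalls the Cartier operator and constructs $X$. Section 2 produces the non-closed forms. Section 3 treats Witt vector cohomology and Brauer groups, and section 4 deals with arbitrary varieties.

\section{Admissible surfaces}

This section fixes notation, introduces our surfaces, and records the one property of a dominating variety that will be used later.

\subsection{The Cartier operator}\label{ss:cartier}

A reference for this subsection is \cite{Ill} 0.2. Let $Y$ be a smooth variety over $k$, and let $Z_1\subset\Omega^1_Y$ be the sheaf of closed $1$-forms. The Cartier operator $C:Z_1\to\Omega^1_Y$ is a surjective map of abelian sheaves with kernel $d\cO_Y$. It commutes with pullback, and
\[
C(f^p\eta)=f\,C(\eta),\qquad C(f^{p-1}df)=df.
\]
Put $Z_0=\Omega^1_Y$ and $B_0=0$, and define
\[
Z_{n}=\{\eta\in Z_1\mid C\eta\in Z_{n-1}\},\qquad B_{n}=\{\eta\in Z_1\mid C\eta\in B_{n-1}\}.
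\]
Thus $\eta\in Z_n$ if and only if $\eta,C\eta,\dots,C^{n-1}\eta$ are successively defined and closed. We have $B_n\subset B_{n+1}\subset Z_m$ for all $m$ and $n$, and there are exact sequences
\begin{equation}\label{eq:BZ}
0\longrightarrow B_n\longrightarrow Z_n\xrightarrow{\;C^n\;}\Omega^1_Y\longrightarrow0.
\end{equation}
The sheaves $B_n$ and $Z_n$ are coherent over $\cO_Y^{p^n}$, and their formation commutes with \'etale base change. If $L=k(Y)$, we write $Z_n(L)$ for the generic stalk of $Z_n$. It is an $L^{p^n}$-subspace of $\Omega^1_L$.

\subsection{Construction of the surfaces}\label{ss:surfaces}

Let $E$ be an ordinary elliptic curve over $k$. Put $A=E\times E$ and $\Theta=\{0\}\times E+E\times\{0\}$.

\begin{definition}
Let $N\geq1$. A smooth projective surface $X$ is \emph{admissible of level $N$} if, for some ordinary $E$, there is a generically \'etale morphism $a:X\to A$ such that
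\[
a^*H^0(A,\Omega^1_A)\subset H^0\big(X,\Omega^1_X(-pN\,a^*\Theta)\big).
\]
\end{definition}

The equations in the next proof are of the kind used in \cite{Mum}.

\begin{lemma}\label{lem:exist}
Admissible surfaces of every level exist.
\end{lemma}

\begin{proof}
Cover $A$ by finitely many affine opens $U_j$ on which $N\Theta$ is the divisor of a function $c_j$. Choose finitely many generators $w_{ji}$ of the $k$-algebra $\cO(U_j)$. The polynomials
\[
T^p+c_j^pT-w_{ji}
\]
are separable over $k(A)$. Let $X$ be a projective resolution of the normalization of $A$ in their common splitting field, and let $a:X\to A$ be the natural map. It is generically \'etale.

A root $z_{ji}$ of the above polynomial is integral over $\cO(U_j)$, so it is regular on $a^{-1}(U_j)$. Differentiating its equation gives $dw_{ji}=c_j^p\,dz_{ji}$. Since the $dw_{ji}$ generate $\Omega^1_{U_j}$, the map $a^*\Omega^1_A\to\Omega^1_X$ has image in $\Omega^1_X(-pN\,a^*\Theta)$.
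\end{proof}

Any admissible surface can serve as the surface $X$ of the introduction.

\subsection{Varieties dominating an admissible surface}

\begin{lemma}\label{lem:setup}
Let $X$ be admissible of level $N$, and let $Y$ be a smooth proper variety dominating $X$. Put $L=k(Y)$. Then there are an ordinary elliptic curve $E$ and a surjective morphism $g:Y\to A=E\times E$ such that
\begin{enumerate}
\item the subfield $K=k(A)$ of $L$ is not contained in $L^p$;
\item $g^*H^0(A,\Omega^1_A)\subset H^0\big(Y,\Omega^1_Y(-pN\,g^*\Theta)\big)$.
\end{enumerate}
If $Y$ is a surface, the inseparable degree of $g$ is at most that of $Y\dashrightarrow X$.
\end{lemma}

\begin{proof}
Since $\bigcap_eL^{p^e}=k$, there is a largest $e\geq 0$ with $k(X)\subset L^{p^e}$. The subfield $k(X)^{1/p^e}$ of $L$ is the function field of the base change of $X$ along an automorphism of $k$. This base change is again admissible of level $N$. Replacing $X$ by it, we may assume that $k(X)\not\subset L^p$. The inseparable degree does not increase in this step.

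The extension $k(X)/K$ is finite and separable, so $k(X)=K\cdot k(X)^p$. This gives (1) and the last assertion.

A rational map from a smooth variety to an abelian variety is a morphism. So the composite $Y\dashrightarrow X\to A$ is a morphism $g$, and it is surjective as $Y$ is proper. The map $Y\dashrightarrow X$ is defined outside a closed subset of codimension $\geq2$, and there (2) holds by pullback. Sections of a vector bundle on $Y$ extend across such a subset.
\end{proof}

\section{Non-closed differential forms}

In this section we prove Theorem \ref{thA}. We first find a rational form with a non-closed Cartier iterate, and then make it regular on an \'etale cover.

\subsection{Field theoretic preparations}

Let $L$ be a finitely generated extension of $k$, and let $x\in L\setminus L^p$.

\begin{lemma}\label{lem:digits}
Let $h\in L$ and $n\geq0$. If $x^ih\,dx\in Z_n(L)$ for all $i\geq0$, then $h\in L^{p^n}(x)$.
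\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $n\geq1$. The form $h\,dx$ is closed, so $dh\wedge dx=0$. Thus $h$ and $x$ are $p$-dependent. Since $x\notin L^p$, we can write
\[
h=\sum_{i=0}^{p-1}h_i^px^i,\qquad h_i\in L.
\]
The form $x^b\,dx$ is exact unless $p\mid b+1$. Hence, for $0\leq i<p$ and $j\geq0$,
\[
x^jh_i\,dx=C\big(x^{pj+p-1-i}h\,dx\big)\in Z_{n-1}(L).
\]
By induction $h_i\in L^{p^{n-1}}(x)$ for every $i$. Therefore $h\in L^{p^n}(x)$.
\end{proof}

\begin{lemma}\label{lem:depth}
Let $K\subset L$ be a subfield that contains $k(x)$ and has transcendence degree $\geq2$ over $k$. Then $K\,dx\not\subset Z_n(L)$ for some $n\geq1$.
\end{lemma}

\begin{proof}
Suppose not, and choose $y\in K$ transcendental over $k(x)$. By Lemma \ref{lem:digits}, $y\in L^{p^n}(x)$ for all $n$. Let $\kappa$ be the algebraic closure of $k(x)$ in an algebraic closure of $L$. The compositum $L\kappa$ is finitely generated over $\kappa$, and $y$ is a $p^n$-th power in it for every $n$. But $y$ is transcendental over $\kappa$, so some discrete valuation of $L\kappa$ is non-zero on $y$. This is a contradiction.
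\end{proof}

For a divisor $D$ on a smooth projective variety, we regard $H^0(D)$ as a space of rational functions.

\begin{lemma}\label{lem:span}
Let $q$ be a power of $p$. For $i=1,2$, let $D_i$ be a divisor of degree $\geq q+1$ on an elliptic curve $E_i$. Put $K'=k(E_1\times E_2)$. Then $H^0(D_1)\otimes H^0(D_2)$ spans $K'$ over $K'^q$.
\end{lemma}

\begin{proof}
Choose a point $P\in E_i$ outside the support of $D_i$. By Riemann--Roch, $h^0(D_i-jP)=\deg D_i-j$ for $0\leq j\leq q$. So $H^0(D_i)$ contains functions of orders $0,1,\dots,q-1$ at $P$. These orders are distinct modulo $q$, so the functions are linearly independent over $k(E_i)^q$. They form a basis of $k(E_i)$, which has degree $q$ over $k(E_i)^q$. Finally, $K'$ is generated as a $K'^q$-algebra by $k(E_1)$ and $k(E_2)$.
\end{proof}

\subsection{Non-closed forms on \'etale covers}

\subsubsection{}\label{sss:notation}
Let $X$, $Y$, $g$ and $K\subset L$ be as in Lemma \ref{lem:setup}. The field $K$ is generated by the function fields of the two factors of $A$. After exchanging the factors if necessary, the first one contains an element $x\notin L^p$.

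As $E$ is ordinary, the first factor carries a non-zero regular form $\omega$ with $C\omega=\omega$. We keep the notation $\omega$ for its pullbacks. In $\Omega^1_L$ we have $K\omega=K\,dx$. By Lemma \ref{lem:depth} there is an integer $n\geq1$ with
\begin{equation}\label{eq:n}
K\omega\subset Z_{n-1}(L),\qquad K\omega\not\subset Z_n(L).
\end{equation}
Put $q=p^n$.

\begin{theorem}\label{th:forms}
For $i=1,2$, let $\varphi_i:E_i\to E$ be a separable isogeny of degree $d_i$, with $Nd_i>2q$. Let $Y'$ be a connected component of $Y\times_A(E_1\times E_2)$. Then the image of
\[
d\circ C:H^0(Y',Z_1)\longrightarrow H^0(Y',\Omega^2_{Y'})
\]
has dimension at least $N^2d_1d_2/9q^2$.
\end{theorem}

\begin{proof}
Put $K'=k(E_1\times E_2)$ and $L'=k(Y')$. Then $K'\subset L'$, and the extensions $K'/K$ and $L'/L$ are finite and separable. In particular $K$ spans $K'$ over $K'^q$. So \eqref{eq:n} gives $K'\omega\subset Z_{n-1}(L')$, and we can define an additive map
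\[
\lambda:K'\longrightarrow\Omega^2_{L'},\qquad\lambda(h)=d\,C^{n-1}(h\omega).
\]
It satisfies
\begin{equation}\label{eq:lambda}
\lambda(s^qh)=s^p\lambda(h)\qquad(s,h\in K').
\end{equation}
By \eqref{eq:n} and the injectivity of $\Omega^2_L\to\Omega^2_{L'}$, the map $\lambda$ is not zero.

Set
\[
m_i=\Big\lfloor\frac{Nd_i-1}{q}\Big\rfloor-1,\qquad D_i=N\varphi_i^*[0]-qm_i[0].
\]
Then $m_i\geq1$ and $\deg D_i\geq q+1$. Also $Nd_i\leq q(m_i+2)\leq3qm_i$. By Lemma \ref{lem:span} and \eqref{eq:lambda}, there is $h\in H^0(D_1)\otimes H^0(D_2)$ with $\lambda(h)\neq0$.

Let $S=H^0(m_1[0])\otimes H^0(m_2[0])$, a space of dimension $m_1m_2$. For $s\in S$, the function $f=s^qh$ has poles bounded by $N(\varphi_1\times\varphi_2)^*\Theta$. By Lemma \ref{lem:setup} (2), the form $f^p\omega$ is regular on $Y'$. It is closed, and
\[
C(f^p\omega)=f\omega\in Z_{n-1}(L').
\]
The Cartier operator takes closed regular forms to regular forms. Hence $\gamma_s=C^{n-1}(f^p\omega)$ is a closed regular form on $Y'$, and
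\[
d\,C\gamma_s=\lambda(f)=s^p\lambda(h).
\]
As $s$ runs through a basis of $S$, these $2$-forms are linearly independent over $k$. Their number is $m_1m_2\geq N^2d_1d_2/9q^2$.
\end{proof}

The next lemma is a quantitative form of a standard observation about the Cartier operator and first de Rham cohomology, cf. \cite{Oda} and \cite{Ill} II.6.

\begin{lemma}\label{lem:torsion}
For any smooth proper variety $Y'$ we have
\[
\dim_k H^2_{\cris}(Y'/W)[p]\geq\dim_k\,dC\big(H^0(Y',Z_1)\big).
\]
\end{lemma}

\begin{proof}
Consider the functorial $p^{-1}$-linear map
\[
v:H^1_{\dR}(Y')\longrightarrow H^0(Y',Z_1/B_1)\xrightarrow{\;C\;}H^0(Y',\Omega^1).
\]
The image of $d\circ v$ contains $dC(H^0(Y',Z_1))$. The Albanese map of $Y'$ induces an isomorphism on $H^1_{\cris}$ (\cite{Ill} II.3.11.2), and global $1$-forms on an abelian variety are closed. So $d\circ v$ vanishes on the image of $H^1_{\cris}(Y'/W)$. The lemma now follows from the exact sequence
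\[
0\longrightarrow H^1_{\cris}(Y'/W)/p\longrightarrow H^1_{\dR}(Y')\longrightarrow H^2_{\cris}(Y'/W)[p]\longrightarrow0.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:tower}
Theorem \ref{thA} holds for every admissible surface $X$.
\end{corollary}

\begin{proof}
If $\ell\neq p$, let $\varphi_1=\varphi_2$ be multiplication by $\ell^m$. If $\ell=p$, let $\varphi_1=\varphi_2$ be the iterated Verschiebung $E^{(p^m)}\to E$, which is separable of degree $p^m$ because $E$ is ordinary. Choose connected components $Y_m$ of the pullbacks to $Y$, compatibly in $m$.

Each $Y_m\to Y$ is \'etale and Galois. Its group is a subgroup of $\ker\varphi_1\times\ker\varphi_2$, so it is an abelian $\ell$-group of order at most $d_1d_2$. Theorem \ref{th:forms} and Lemma \ref{lem:torsion} give both inequalities with $c=1/9q^2$. The lower bound in Theorem \ref{th:forms} tends to infinity with $m$, so the tower does not stabilize.
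\end{proof}

\subsection{Bounded inseparable degree}

If $q$ is known in advance, a large level can replace the \'etale cover.

\begin{corollary}\label{cor:bounded}
Let $r\geq0$, and let $X$ be admissible of level $N>2p^{r+1}$. Let $Y$ be a smooth proper surface dominating $X$ with inseparable degree at most $p^r$. Then $Y$ has a non-closed global $1$-form, and $H^2_{\cris}(Y/W)$ has non-zero torsion.
\end{corollary}

\begin{proof}
We use the notation of \ref{sss:notation}, and put $q'=p^{n-1}$. By \eqref{eq:n} and Lemma \ref{lem:digits}, $K\subset L^{q'}(x)$. We have $[L:L^{q'}]=q'^2$ and $[L^{q'}(x):L^{q'}]\leq q'$. So $L/L^{q'}(x)$ is purely inseparable of degree at least $q'$. It follows that $q'\leq p^r$, and hence $N>2q$. Apply Theorem \ref{th:forms} with $\varphi_1=\varphi_2=\mathrm{id}$, and then Lemma \ref{lem:torsion}.
\end{proof}

\section{Witt vector cohomology and Brauer groups}

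Non-closed forms need not descend along an \'etale cover. Here we extract from them two properties that do descend along covers of $p$-power degree, and we deduce Theorem \ref{thB}.

\subsection{Cohomological preparations}

Let $Y$ be a smooth proper variety. We write $\Br(Y)=H^2_{\et}(Y,\Gm)$ and $H^2(Y,W\cO_Y)=\varprojlim_nH^2(Y,W_n\cO_Y)$.

From now on, let $c\in k$ act on $B_n$ as multiplication by $c^{p^{n-1}}$. Since $k$ is perfect, this changes neither dimensions nor linear independence. It makes $C:B_{n+1}\to B_n$ linear. We attach to $Y$ the $k$-vector space and the abelian group
\[
T(Y)=\varprojlim_{C}H^1(Y,B_n),\qquad U(Y)=H^1_{\et}(Y,\Omega^1_{\log}).
\]
Here $\Omega^1_{\log}$ is the \'etale sheaf of logarithmic forms. It sits in two exact sequences of \'etale sheaves (\cite{Mil} III.4):
\begin{gather}
0\longrightarrow\Gm\xrightarrow{\;p\;}\Gm\xrightarrow{d\log}\Omega^1_{\log}\longrightarrow0,\label{eq:kummer}\\
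0\longrightarrow\Omega^1_{\log}\longrightarrow Z_1\xrightarrow{1-C}\Omega^1_Y\longrightarrow0.\label{eq:log}
\end{gather}

\begin{lemma}\label{lem:translate}
\begin{enumerate}
\item If $T(Y)$ has infinite dimension, then $H^2(Y,W\cO_Y)$ is not finitely generated over $W$.
\item If $U(Y)$ is infinite, then so is $\Br(Y)[p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use Serre's exact sequences (\cite{Ser} \S7)
\[
0\longrightarrow W_n\cO_Y\xrightarrow{\;F\;}W_n\cO_Y\longrightarrow B_n\longrightarrow0,\qquad
(a_0,\dots,a_{n-1})\longmapsto\sum_{i}a_i^{p^{n-1-i}-1}da_i.
\]
The formula shows that restriction of Witt vectors corresponds to $C$. All the cohomology groups of these sheaves have finite length over $W$, so inverse limits preserve exactness. We obtain an exact sequence of semilinear maps
\[
0\to\varprojlim_n\coker\big(F\mid H^1(Y,W_n\cO_Y)\big)\to T(Y)\to\ker\big(F\mid H^2(Y,W\cO_Y)\big)\to0.
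\]
The cokernel of $F$ on $H^1(Y,W_n\cO_Y)$ has the same length as the kernel. That kernel is $H^0(Y,B_n)$, because $F$ is bijective on $H^0(Y,W_n\cO_Y)=W_n(k)$. So the left term has dimension at most $h^0(Y,\Omega^1_Y)$.

The right term is therefore an infinite dimensional $k$-vector space. It is a $W$-submodule of $H^2(Y,W\cO_Y)$, and $W$ is noetherian. This proves (1).

(2) From \eqref{eq:kummer} we get an exact sequence
\[
0\longrightarrow\Pic(Y)/p\longrightarrow U(Y)\longrightarrow\Br(Y)[p]\longrightarrow0.
\]
The group $\Pic(Y)/p$ is finite, since $\Pic^0(Y)$ is divisible and the N\'eron--Severi group is finitely generated.
\end{proof}

\subsection{Varieties with a non-closed form}

Nygaard \cite{Nyg} proved that a surface with finitely generated $H^2(W\cO)$ has only closed global $1$-forms. We need a version of this in any dimension, stated in terms of $T$ and $U$, and we give a direct proof.

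\begin{proposition}\label{prop:nygaard}
Let $Y$ be a smooth proper variety with a non-closed global $1$-form. Then $T(Y)$ has infinite dimension and $U(Y)$ is infinite.
\end{proposition}

\begin{proof}
Put
\[
H=H^0(Y,\Omega^1_Y),\qquad H_1=H^0(Y,Z_1),\qquad H_\infty=\bigcup_jH^0(Y,B_j).
\]
Then $H_\infty\subset H_1$, and $\dim H_1<\dim H$ by assumption.

We begin with $T(Y)$. The Cartier operator induces a semilinear map $H_1/H_\infty\to H/H_\infty$, which cannot be surjective. Choose $\eta\in H$ outside $C(H_1)+H_\infty$. Let $\delta_r:H\to H^1(Y,B_r)$ be the connecting map of \eqref{eq:BZ}. For $1\leq r\leq n$, let $e_{n,r}$ be the image of $\delta_r(\eta)$ in $H^1(Y,B_n)$. Put $e_{n,r}=0$ for $r\leq0$.

We claim that $e_{n,1}\neq0$. Otherwise, on some open cover of $Y$, there are closed forms $\eta_\alpha$ with $C\eta_\alpha=\eta$, and sections $b_\alpha$ of $B_n$ with $\eta_\alpha-\eta_\beta=b_\alpha-b_\beta$. The forms $\eta_\alpha-b_\alpha$ glue to some $\gamma\in H_1$. Locally $\eta-C\gamma=Cb_\alpha$, so $\eta-C\gamma\in H_\infty$. This contradicts the choice of $\eta$.

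If $\tilde\eta$ is a local lift of $\eta$ under $C^r$, then $C\tilde\eta$ is a local lift under $C^{r-1}$. So the semilinear endomorphism of $H^1(Y,B_n)$ induced by $C:B_n\to B_{n-1}\subset B_n$ sends $e_{n,r}$ to $e_{n,r-1}$. Together with the claim, this shows that $e_{n,1},\dots,e_{n,n}$ are linearly independent. For the same reason, the transition map $H^1(Y,B_{n+1})\to H^1(Y,B_n)$ sends $e_{n+1,r}$ to $e_{n,r-1}$. Hence
\[
t_i=(e_{n,n-i})_{n\geq1}\qquad(i\geq0)
\]
are elements of $T(Y)$, and they are linearly independent.

We turn to $U(Y)$. By \eqref{eq:log} it contains $H/(1-C)H_1$. Let $\gamma_1,\dots,\gamma_b$ be a basis of $H_1$. Then $(1-C)H_1$ is the image, on $k$-points, of the homomorphism of algebraic groups
\[
\mathbb{G}_a^b\longrightarrow H,\qquad(c_i)\longmapsto\sum_i\big(c_i^p\gamma_i-c_i\,C\gamma_i\big).
\]
This image is a closed subgroup of dimension at most $b<\dim H$. So it has infinite index.
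\end{proof}

\subsection{Descent along \'etale $p$-covers}

The following d\'evissage is familiar from the proof of the Deuring--Shafarevich formula, cf. \cite{Cre}.

\begin{lemma}\label{lem:descent}
Let $\pi:Y'\to Y$ be an \'etale Galois cover of smooth proper varieties whose group $G$ is a $p$-group. If $T(Y)$ has finite dimension, then so does $T(Y')$. If $U(Y)$ is finite, then so is $U(Y')$.
\end{lemma}

\begin{proof}
The $G$-module $\Fp[G]$ has a filtration whose graded pieces are trivial of dimension one. So $\pi_*\Fp$ has a filtration by locally constant sheaves
\[
0=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_{|G|}=\pi_*\Fp,\qquad\Lambda_j/\Lambda_{j-1}\simeq\Fp.
\]
Let $\mathcal{F}$ be one of the \'etale sheaves $B_n$ or $\Omega^1_{\log}$ on $Y$. Then $\pi^{-1}\mathcal{F}$ is the corresponding sheaf on $Y'$, and $\pi_*\pi^{-1}\mathcal{F}=\mathcal{F}\otimes_{\Fp}\pi_*\Fp$. For each $j$ we have an exact sequence
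\[
H^1_{\et}(Y,\mathcal{F}\otimes\Lambda_{j-1})\longrightarrow H^1_{\et}(Y,\mathcal{F}\otimes\Lambda_j)\longrightarrow H^1_{\et}(Y,\mathcal{F}).
\]
For $\mathcal{F}=\Omega^1_{\log}$, induction on $j$ gives $|U(Y')|\leq|U(Y)|^{|G|}$.

For $\mathcal{F}=B_n$, \'etale and Zariski cohomology agree. The sequences consist of finite dimensional $k$-vector spaces and are compatible with $C$. They remain exact in the limit over $n$, and we get $\dim T(Y')\leq|G|\dim T(Y)$.
\end{proof}

\begin{theorem}\label{th:witt}
Let $Y$ be a smooth proper variety dominating an admissible surface. Then $H^2(Y,W\cO_Y)$ is not finitely generated over $W$, and $\Br(Y)[p]$ is infinite.
\end{theorem}

\begin{proof}
Apply Corollary \ref{cor:tower} with $\ell=p$. It gives an \'etale Galois cover $Y'\to Y$ of $p$-power degree that carries a non-closed global $1$-form. By Proposition \ref{prop:nygaard}, $T(Y')$ has infinite dimension and $U(Y')$ is infinite. By Lemma \ref{lem:descent} the same holds for $Y$. We conclude with Lemma \ref{lem:translate}.
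\end{proof}

\section{Alterations of arbitrary varieties}

It remains to place an admissible surface under an alteration of a given variety.

\subsection{Reduction to admissible surfaces}

We use de Jong's theorem (\cite{dJ} Theorem 4.1) in the following form: a proper variety over a perfect field has a generically \'etale alteration that is smooth and projective.

\begin{theorem}\label{th:all}
Let $V$ be a proper variety of dimension $d\geq2$, and let $X$ be an admissible surface. Then $V$ has a smooth projective generically \'etale alteration $V'$ that dominates $X$. The conclusions of Theorems \ref{thA} and \ref{thB} hold for every smooth proper variety dominating $V'$.
\end{theorem}

\begin{proof}
Choose a separating transcendence basis $t_1,\dots,t_d$ of $k(V)$. By choosing one for $k(X)$ as well, we can regard $k(X)$ as a finite separable extension of $k(t_1,t_2)$ inside a separable closure of $k(V)$. The compositum $k(V)\cdot k(X)$ is then finite and separable over $k(V)$.

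Apply de Jong's theorem to the normalization of $V$ in this compositum, and call the result $V'$. Then $V'\to V$ is generically \'etale, and $k(X)\subset k(V')$. Any variety dominating $V'$ dominates $X$, so Corollary \ref{cor:tower} and Theorem \ref{th:witt} apply.
\end{proof}

\end{document}
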